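\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,url}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\PSl}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\pP}{\mathfrak p}
\newcommand{\qQ}{\mathfrak q}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\XX}{\mathcal X}

\begin{document}
\title{The irreducible factors of a fake product of projective lines\\ have dimension at most four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider smooth compact quotients $\Gamma\backslash\HH^n$ with the Betti numbers of $(\PP^1)^n$, without assuming that the lattice $\Gamma<\PSl_2(\RR)^n$ is irreducible. We show that the irreducible factors of $\Gamma$ can have dimensions $n_1,\ldots,n_r$ if and only if $n_1+\dots+n_r$ is even and every $n_i\le4$. Each factor of dimension at least two is defined over a number field of degree at most five, and this bound is also attained. We construct examples which are not products in every even dimension.
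\end{abstract}

\section{Introduction}
Let $\HH$ be the upper half plane and $\Gamma<\PSl_2(\RR)^n$ a cocompact torsion-free lattice. Following D\v zambi\'c \cite{Dz}, we call $X_\Gamma=\Gamma\backslash\HH^n$ a \emph{fake $(\PP^1)^n$} if it has the Betti numbers of $(\PP^1)^n$. For irreducible $\Gamma$, D\v zambi\'c proved that there are finitely many such varieties and that $n\le412$. He obtained $n\le 4$ when $\Gamma$ lies in the norm-one group of a maximal quaternion order, and gave two examples with $n=4$. He also asked for reducible examples which are not products of smaller ones \cite[Remark 2.3]{Dz}. For $n=2$, the reducible case was classified by Bauer, Catanese and Grunewald \cite{BCG}, and the possible commensurability classes in the irreducible case were listed by Linowitz, Stover and Voight \cite{LSV}. For $n\geq4$, D\v zambi\'c and Thillaisundaram \cite{DT} excluded quotients of products of curves by groups acting faithfully on each curve.

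Without irreducibility $n$ is unbounded, but one can try to bound the irreducible pieces of $\Gamma$. After reordering the coordinates there is a unique decomposition $\PSl_2(\RR)^n=G_1\times\dots\times G_r$, with $G_i=\PSl_2(\RR)^{n_i}$, such that the projection $\Gamma_i$ of $\Gamma$ to $G_i$ is an irreducible lattice. The group $\Gamma$ has finite index in $\prod\Gamma_i$. We call $\Gamma_i$ a \emph{factor of dimension $n_i$} and $(n_1,\ldots,n_r)$ the \emph{type} of $X_\Gamma$. A factor may have torsion and odd dimension, so it need not define a fake product itself.\\

\noindent\textbf{Theorem A} (see Theorems \ref{three} and \ref{main})
Let $X_\Gamma$ be any fake $(\PP^1)^n$. Every factor of $\Gamma$ has dimension at most $4$. The factors of dimension at least $2$ are defined over number fields of degree at most $5$, and up to conjugacy they belong to a finite set which is independent of $n$.\\

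\noindent Both bounds are optimal, and parity is the only other restriction on the type:\\

\noindent\textbf{Theorem B} (see Theorems \ref{ex31}--\ref{cyclic})
A fake $(\PP^1)^n$ of type $(n_1,\ldots,n_r)$ exists if and only if $n=\sum n_i$ is even and all $n_i\le4$. There is one of type $(3,1)$ whose first factor is defined over a quintic field. For every even $n$ there is a fake $(\PP^1)^n$ which is not a product.\\

The setting of \cite{Dz} is the case $r=1$. We do not enumerate the finite set in Theorem A.

Section \ref{bounds} combines Borel's volume formula with discriminant bounds for class fields, a method due to Chinburg and Friedman \cite{CF} and used in \cite{Dz,LSV}. It proves Theorem A except for factors of dimension $3$ or $5$ over three sextic fields. These satisfy our numerical conditions, and Section \ref{sextic} excludes them by studying their finite quotients. The examples in Section \ref{examples} adapt constructions of surfaces from \cite{BCG}. Numerical data are collected in Section \ref{tables}.

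\section{Quotients of the polydisc and their factors}
For a cocompact lattice $\Lambda<\PSl_2(\RR)^d$ put $\chi(\Lambda)=(4\pi)^{-d}\operatorname{vol}(\Lambda\backslash\HH^d)$. If $\Lambda$ is torsion-free, then by Hirzebruch's proportionality theorem $X_\Lambda$ has Euler number $(-2)^d\chi(\Lambda)$ and holomorphic Euler characteristic $(-1)^d\chi(\Lambda)$. In that case $\chi(\Lambda)$ is an integer, divisible by the order of every group acting freely and holomorphically on $X_\Lambda$. A fake $(\PP^1)^n$ has even dimension and $\chi(\Gamma)=1$.

Let $X_\Gamma$ be a fake $(\PP^1)^n$. We single out the factor $\Gamma_1$ and put
$$d=n_1,\qquad \Phi=\Gamma\cap(G_2\times\dots\times G_r),\qquad F=\Phi\backslash\HH^{n-d}.$$
The group $\Gamma_1=\Gamma/\Phi$ acts on the compact manifold $F$ through a finite quotient. If $r=1$, then $F$ is a point and $\chi(\Phi)=1$. For products of curves, the divisibility in the next lemma is familiar from \cite{BCG,DT}.

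\begin{lemma}\label{fibre}
\begin{enumerate}
\item A non-trivial element of finite order in $\Gamma_1$ has no fixed point on $F$.
\item For any lattice $\Lambda\supset\Gamma_1$, the number $N=1/\chi(\Lambda)$ equals $[\Lambda:\Gamma_1]\chi(\Phi)$. It is an integer divisible by the order of every finite subgroup of $\Lambda$.
\item If $d$ is odd, then $N\ge\chi(\Phi)\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
An element of $\Gamma_1$ with fixed points on both $\HH^d$ and $F$ has a lift to $\Gamma$ with a fixed point on $\HH^n$, so it is trivial. This proves (1). The formula for $N$ follows from $\chi(\Gamma_1)\chi(\Phi)=\chi(\Gamma)=1$. A finite group $H<\Lambda$ acts on $\Lambda/\Gamma_1$, and by (1) the stabilizers have orders dividing $\chi(\Phi)$. Hence $|H|$ divides $\chi(\Phi)$ times the length of each orbit, which gives (2). Finally, if $\chi(\Phi)=1$, then $\Gamma_1$ is torsion-free. For odd $d$ its Euler number is negative, so it has rational cohomology in some odd degree. This cohomology injects into that of $\Gamma$, which is impossible.
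\end{proof}

\subsection{Arithmetic factors}
Suppose that $d\ge2$. By Margulis' theorem, $\Gamma_1$ comes from a quaternion division algebra $A$ over a totally real field $k$, split at exactly $d$ real places. Let $m$ be the degree and $d_k$ the discriminant of $k$, and write $q_\pP$ for the norm of a prime $\pP$. Let $D$ be the set of finite primes ramified in $A$, so that $|D|\equiv m-d \bmod 2$. Let $A^+$ be the group of elements of totally positive reduced norm.

By \cite{Bo}, $\Gamma_1$ lies in the normalizer $\Lambda<A^+/k^*$ of an Eichler order $\OO$ of square-free level. Let $S$ be the set of primes dividing the level, and put $T=D\cup S$, $s=|T|$ and $\Lambda^1=\OO^1/\{\pm1\}$. Let $\mathcal C$ be the narrow class group of $k$ modulo squares. Denote by $L$ the class field of $\mathcal C/\langle T\rangle$ and put $h=[L:k]$.

\begin{lemma}[{see \cite{Bo,CF}}]\label{volume}
The reduced norm identifies $\Lambda/\Lambda^1$ with the group $\Sigma_T<k^*/k^{*2}$ of totally positive classes with even valuation outside $T$. We have $|\Sigma_\emptyset|=|\mathcal C|$, $|\Sigma_T|=2^sh$, and
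$$\chi(\Lambda^1)=2^{1-m}|\zeta_k(-1)|\prod_{\pP\in D}(q_\pP-1)\prod_{\pP\in S}(q_\pP+1).$$
\end{lemma}

From now on $N=1/\chi(\Lambda)$ for this $\Lambda$. Use $|\zeta_k(-1)|=(2\pi^2)^{-m}d_k^{3/2}\zeta_k(2)$ and keep only the Euler factors at $T$. This gives
\begin{equation}\label{basic}
NC\,d_k^{3/2}\le\frac h2(4\pi^2)^m,\qquad C=\prod_{\pP\in T}c_\pP,\qquad
c_\pP=\begin{cases}q_\pP^2/(2q_\pP+2)&\pP\in D,\\ q_\pP^2/(2q_\pP-2)&\pP\in S.\end{cases}
\end{equation}
For $\pP\in D$ of norm $2,3,4,5,7$ we have $c_\pP=\frac23,\frac98,\frac85,\frac{25}{12},\frac{49}{16}$. For $\pP\in S$ we have $c_\pP\ge2$.

The following sources of torsion are standard, compare \cite{LSV}.

\begin{lemma}\label{torsion}
\begin{enumerate}
\item Let $\xi$ be a root of unity of order $4$, resp.\ of odd prime order $\ell$, with $[k(\xi):k]=2$. Suppose that no prime of $D$ splits in $k(\xi)$ and that the minimal polynomial of $\xi$ over $k$ has a root modulo each prime of $S$. Then $\Lambda^1$ has an element of order $2$, resp.\ $\ell$.
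\item If $T\ne\emptyset$ and $\prod_{\pP\in T}\pP$ is trivial in $\mathcal C$, then $\Lambda$ has an element of order $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) let $\gamma=\xi$. In (2) let $\gamma=\sqrt{-x}$, where $x$ is totally positive and has odd valuation exactly at $T$. The field $k(\gamma)$ embeds in $A$. At each prime, $\gamma$ normalizes a local Eichler order of the same level as $\OO$, so it normalizes a global one. We may conjugate this order by finite ideles of $k(\gamma)$. The extension $k(\gamma)/k$ is ramified at a real place where $A$ splits. By class field theory and strong approximation, these ideles therefore permute the conjugacy classes of such orders transitively. Thus a conjugate of $\gamma$ normalizes $\OO$.
\end{proof}
In particular, $s=0$ implies $6\mid N$.

\section{Bounds for the factors of a fake $(\PP^1)^n$}\label{bounds}
We first bound $h$. The idea of counting $2$-torsion classes by small algebraic integers comes from \cite{BSTTTZ}. We need a version with a constant independent of the degree.

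\begin{lemma}\label{twotorsion}
If $m\ge5$, then $h\le|\mathcal C|\le2\sqrt{d_k}$.
\end{lemma}
\begin{proof}
Put $\delta=d_k^{1/m}$. Let $x$ represent a class in $\Sigma_\emptyset$, with $(x)=\mathfrak a^2$. For the form $\Tr(x\alpha^2)$ the lattice $\mathfrak a^{-1}$ has covolume $\sqrt{d_k}$. Poisson summation gives $\sum_{\alpha\in\mathfrak a^{-1}}e^{-\Tr(x\alpha^2)/\delta}\ge\pi^{m/2}$. For $\alpha\neq0$, the number $\beta=x\alpha^2$ is a totally positive integer in the class of $x$, and it determines $\pm\alpha$. Hence
$$\tfrac12(\pi^{m/2}-1)\,|\mathcal C|\le\sum_{\beta\in\OO_k,\ \beta\gg0}e^{-\Tr(\beta)/\delta}.$$
Graham and Vaaler \cite{GV} constructed a continuous function $M\ge0$ on $\RR$ such that $M(t)\ge e^{-t}$ for $t\ge0$, $\int M=(1-e^{-1})^{-1}$, and $\widehat M(u)=0$ for $|u|\ge1$. The last sum is at most $\sum_{\beta\in\OO_k}\prod_iM(\beta_i/\delta)$, where the $\beta_i$ are the conjugates of $\beta$. A non-zero element of the inverse different has a conjugate of absolute value at least $1/\delta$. So in Poisson summation only the zero term survives, and the sum is at most $(1-e^{-1})^{-m}\sqrt{d_k}$. Finally, $(1-e^{-1})^{-m}<\pi^{m/2}-1$ for $m\ge5$.
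\end{proof}

Let $f(u)=9(\sin u-u\cos u)^2/u^6$, let $\gamma_0$ be Euler's constant, and for $\tau>0$ put
\begin{align*}
a&=\gamma_0+\log4\pi-\int_0^\infty\frac{1-f(\tau x)}{\sinh x}\,dx,&
b&=\int_0^\infty\frac{f(\tau x)}{2\cosh^2(x/2)}\,dx,\\
w(q)&=4\log q\sum_{j\ge1}\frac{f(\tau j\log q)}{1+q^j},&E&=\frac{12\pi}{5\tau}.
\end{align*}
Let $L'/k$ be an extension of degree $g$, unramified at all finite primes, and suppose that $L'$ has $r_1$ real places. The unconditional Odlyzko--Poitou bound \cite{Po} for $L'$, divided by $g$, gives
\begin{equation}\label{poitou}
\log d_k\ge ma+\frac{br_1-E}{g}+\sum_{\pP\text{ totally split in }L'}w(q_\pP).
\end{equation}
Let $\kappa$ be the minimum of $\frac32w(q)+\log\frac{q^2}{2q+2}$ over all prime powers $q$. Table \ref{constants} gives bounds for $a,b,E,\kappa$. If $L'\subset L$, then (\ref{basic}), (\ref{poitou}) and $\log4\pi^2<3.676$ yield
\begin{equation}\label{combined}
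\log\frac h{2N}\ge\Big(\frac32a-3.676\Big)m+\frac{3(br_1-E)}{2g}+\kappa s.
\end{equation}
Taking $\tau=2/3$ and $g=4$ in (\ref{poitou}), we also find:
\begin{equation}\label{four}
\text{if }|\mathcal C|\ge4,\text{ then }d_k>1.4\cdot10^6\text{ for }m=6,\text{ and }d_k>2.4\cdot10^7\text{ for }m=7.
\end{equation}

For the rest of this section we assume that $\Gamma_1$ violates one of the two bounds in Theorem A, that is,
\begin{equation}\label{assumption}
m\ge6\qquad\text{or}\qquad m=d=5.
\end{equation}
In the second case $|D|\ge2$, because $A$ is a division algebra, and $N\ge2$.

\begin{lemma}\label{htwo}
Under the assumption (\ref{assumption}) we have $h\le2$.
\end{lemma}
\begin{proof}
Take $\tau=1/2$. Let $L^+$ be the maximal totally real subfield of $L$ and $h^+=[L^+:k]$. The Galois group of $L/L^+$ is generated by the $m$ complex conjugations, whose product is trivial by the reciprocity law for $-1$. Thus $h\le2^{m-1}h^+$.

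By Lemma \ref{twotorsion} and (\ref{basic}), $NCd_k\le(4\pi^2)^m$. For $\pP\in T$ we have $w(q_\pP)+\log c_\pP\ge\frac23\kappa+\frac13\log\frac23>1.39$, and $\log N>1.79$ if $s=0$. So (\ref{poitou}) for $L^+$ gives $15.08/h^+\ge0.119m+1.39$. Since $h^+$ is a power of $2$, we get $h^+\le4$ and $h\le2^{m+1}$.

Now (\ref{combined}) for $L'=L$ gives
$$\log\frac h2+\frac{22.62}h\ \ge\ 0.719m+\log N+2.3s\ \ge\ 0.719m+1.79.$$
The left side is less than $0.694m+1.42$ for $h\ge16$, and less than $4.3$ for $h=8$. Both are impossible. For $h=4$ it is less than $6.35$, which leaves only $m=6$, $s=0$. In that case (\ref{basic}) gives $d_k<1.2\cdot10^6$, contrary to (\ref{four}).
\end{proof}

\begin{thm}\label{three}
Under the assumption (\ref{assumption}) we have $m=6$, $d\in\{3,5\}$, $S=\emptyset$, $D=\{\pP\}$, $h=2$, and
$$(d_k,q_\pP,N)\in\{(453789,7,4),\ (1387029,3,2),\ (1397493,3,2)\}.$$
\end{thm}
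\begin{proof}
Lemma \ref{htwo} and (\ref{combined}) with $\tau=1$ and $L'=k$ give
\begin{equation}\label{small}
-\log N\ge\log\frac h{2N}\ge1.277m-11.31+1.6s.
\end{equation}
For $m\ge8$ this forces $s=0$ and $N\le3$, contrary to $6\mid N$.

\emph{Degree $7$.} Here (\ref{small}) gives $s\le1$. Since $d_k\ge20134393$ \cite{Vo}, inequality (\ref{basic}) gives $NC<0.83h$. Hence $T=D=\{\pP\}$ with $q_\pP\le4$. By Lemma \ref{torsion}(1), $q_\pP=2$ implies $3\mid N$ and $q_\pP=3$ implies $2\mid N$. In both cases $NC\ge2$. So $q_\pP=4$, $N=1$, $h=2$, and (\ref{basic}) gives $d_k<2.1\cdot10^7$. By Lemma \ref{torsion}(2), $\pP$ is non-trivial in $\mathcal C$. Thus $|\mathcal C|=4$, contrary to (\ref{four}).

\emph{Degree $5$.} Here (\ref{small}) gives $s=2$, so $T=D=\{\pP,\qQ\}$. If $h=2$, an even number of real places ramify in $L$, so $r_1\ge2$ for $L$. Then (\ref{combined}) with $\tau=1$ and $L'=L$ gives $\log N<0.1$, which is false. Therefore $h=1$, and (\ref{small}) gives $N=2$. By Lemma \ref{torsion}(1) one of the two primes, say $\pP$, splits in $k(\sqrt{-3})$. Inequality (\ref{basic}) becomes
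\begin{equation}\label{quintic}
Cd_k^{3/2}<2.398\cdot10^7.
\end{equation}
As $q_\pP\ge3$, we have $C\ge3/4$, and $k$ is one of the nine quintic fields listed in Section \ref{tables}. The prime $3$ is unramified in all of them, so $q_\pP\equiv1\bmod3$. Then $C\ge16/15$ and $d_k\le70601$. In the six remaining fields $2$ is inert, so $C\ge\frac{49}{16}\cdot\frac98$ and $d_k<36497$. Table \ref{fields} now shows that $C>25$ if $d_k=14641$ and $C>12$ if $d_k=24217$. Both contradict (\ref{quintic}).

\emph{Degree $6$, $s\ge2$.} By (\ref{small}), $s=2$, $h=2$ and $N=1$. By Lemma \ref{torsion}(2) the two primes of $T$ have different classes in $\mathcal C$. They generate a subgroup of index $2$, so one of them generates a subgroup of index $4$. This prime splits completely in a class field $L'$ with $g=4$. For $\tau=1/2$, (\ref{basic}) and (\ref{poitou}) give the false inequality
$$0\ge6\cdot0.719-5.655+2.3+\log(2/3).$$

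\emph{Degree $6$, $s\le1$.} We have $NC\ge2$. This is clear if $D=\emptyset$. If $D=\{\pP\}$, then $d$ is odd, so $N\ge2$, and $3\mid N$ when $q_\pP=2$. Hence $d_k<1.531\cdot10^6$. Write $q=q_\pP$ if $T=\{\pP\}$. By Lemma \ref{volume},
$$Nt\,\zeta_k(-1)=64h,\qquad\text{where }t=2,\ q-1,\ q+1\ \text{ for }\ T=\emptyset,\ \pP\in D,\ \pP\in S.$$
Thus $128/\zeta_k(-1)$ is an integer, and $k$ is one of the five sextic fields in Table \ref{fields}. In the order listed there, $Nt=12h,\,8h,\,3h,\,2h,\,2h$.

For the last four fields, $T=\emptyset$ contradicts $6\mid N$. If $\pP\in S$, the table leaves only $q\in\{3,7\}$ with $N$ a power of $2$, whereas Lemma \ref{torsion}(1) gives $3\mid N$. If $\pP\in D$, then $N\ge2$, and the table leaves only the last two fields, with $q=3$ and $N=h=2$.

The first field is the real subfield of $\QQ(\xi_{21})$. Here $T=\emptyset$ would imply $7\mid N$. The only prime of norm at most $25$ is the prime of norm $7$, so this is $\pP$. It splits in $\QQ(\xi_{21})=k(\sqrt{-3})$, which is the class field of $\mathcal C$ by (\ref{four}). Hence $h=2$, and $N$ is even by Lemma \ref{torsion}(2). Since $Nt=24$, we get $\pP\in D$ and $N=4$.
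\end{proof}

\section{The three sextic fields}\label{sextic}
\subsection{Finite quotients}
To control the action of $\Gamma_1$ on $F$ we need the following auxiliary statement.

\begin{prop}\label{csp}
Let $A$ be a quaternion algebra over a totally real field $k$, split at $d\ge2$ real places and ramified at another real place. Let $\OO$ be an order in $A$. Then every subgroup of finite index in $\OO^1$ contains a congruence subgroup.
\end{prop}

This is a case of Serre's congruence subgroup conjecture. We know no published proof (see \cite{Ra}), so we include one. The passage to $\pP$-arithmetic groups through reduction modulo $p$ follows Ihara's idea for modular curves \cite{Ih}. The use of monodromy and Hecke orbits is in the spirit of Chai \cite{Ch}.

Choose a totally imaginary quadratic extension $K/k$ inside $A$. Then $\SL_1(A)=\mathrm{SU}(V)$ for a hermitian plane $V$ over $K$, indefinite at $d$ real places and definite at the others. Fix a PEL datum on $V$ and an $\OO_K$-lattice in $V$. Let $n_0\ge3$ be divisible by $2$ and by the primes at which these data are ramified. Let $\Delta<\mathrm{SU}(V)$ be the principal congruence subgroup of level $n_0$. We allow ourselves to replace the local conditions defining $\Delta$ by parahoric ones at finitely many primes of $k$ which split in $K$ and do not divide $n_0$. Call the resulting group $\Pi$.

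Let $p\nmid n_0$ split completely in $K$, and suppose that no prime above $p$ has been modified. Fix $\pP\mid p$ in $k$ and put $W=W(\overline\FF_p)$. Kottwitz's moduli scheme \cite{Ko} of polarized abelian schemes with $\OO_K$-action, at the corresponding level, is smooth over $W$. It has a connected component $\XX$ with $\XX(\CC)=\Pi\backslash\HH^d$. (An element of the stabilizer of this component has multiplier $1$, and its determinant is a root of unity congruent to $1$ modulo $n_0$.) The scheme $\XX$ is projective. Indeed, the toric part of a degeneration would contribute to the Lie algebra at every embedding of $K$, which a definite place forbids. Let $X$ be the special fibre of $\XX$.

The universal $p$-divisible group is a product of groups of height two, indexed by the primes of $K$ above $p$. The factors of dimension one are groups $\GG_1,\dots,\GG_d$ and their duals. The others are \'etale or multiplicative. We choose the embedding $W\subset\CC$ so that $\GG_1$ belongs to a prime above $\pP$. Let $\omega_i$ be the cotangent line of $\GG_i$. Let $Z_i\subset X$ be the locus where $\GG_i$ is supersingular, that is, the zero scheme of the Hasse invariant in $\omega_i^{p-1}$. We use three facts.
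\begin{itemize}
\item By Serre--Tate theory, $\XX$ is formally the product of the deformation spaces of the $\GG_i$. Since the Hasse invariant has simple zeros \cite{KM}, the $Z_i$ are smooth divisors meeting transversally.
\item On $Z_i$ we have $\GG_i\cong\GG_i^{(p^2)}$, so $\omega_i|_{Z_i}$ is torsion.
\item Over $\CC$, the Chern form of $\omega_i$ is a non-zero multiple of the $i$-th area form. Hence $\omega_1\cdots\omega_d\ne0$ and $Z_1\cap\dots\cap Z_d\neq\emptyset$.
\end{itemize}

\begin{lemma}\label{connected}
The inverse image of $Z_1$ in any connected finite \'etale cover $Y\to X$ is connected.
\end{lemma}
\begin{proof}
Suppose that it is the disjoint union of two non-zero divisors $W_1,W_2$. Their normal bundles are torsion, so $W_iW_jH^{d-2}=0$ for all $i,j$ and an ample $H$. Choose positive integers $e_1,e_2$ with $(e_1W_1-e_2W_2)H^{d-1}=0$. By the Hodge index theorem, $e_1W_1-e_2W_2$ is numerically trivial. Over $\overline\FF_p$ it is therefore torsion. We obtain a morphism $\theta:Y\to\PP^1$ with zero set $W_1$ and polar set $W_2$.

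Let $Y\to B$ be its Stein factorization. Since $B$ is a curve over a perfect field, the fibres over a dense open set $B^\circ$ are integral. We may assume that they avoid $W_1\cup W_2$. Let $Y^\circ$ be the inverse image of $B^\circ$.

Choose a large prime $\ell$ which splits completely in $K$, and a prime $\lambda\mid\ell$ of $K$. The $\lambda$-adic Tate module defines a connected tower $X_\infty\to X$ with group $\SL_2(\ZZ_\ell)$. By strong approximation the Hecke action of $\SL_2(\QQ_\ell)$ preserves $X_\infty$. It also preserves the inverse images of the $Z_i$. Let $\mathcal N<\SL_2(\ZZ_\ell)$ be the image of $\ker(\pi_1Y^\circ\to\pi_1B^\circ)$. By \cite[X.1.4]{SGA}, this is the monodromy group of every fibre over $B^\circ$.

We claim that $\mathcal N$ is not central. Since $Z_1$ meets $Z_2$ transversally, $\theta$ is non-constant on a component of the inverse image of $Z_2$. So a general fibre has a point over $Z_2$ and a point not over $Z_2$. Take a finite field over which the fibre and both points are defined. If $\mathcal N\subset\{\pm1\}$, the traces of Frobenius at the two points agree up to sign. These traces lie in $K$, and $\GG_2$ is ordinary at a point exactly when the trace is a unit at the prime belonging to $\GG_2$. This contradiction proves the claim.

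Let $R$ be the ring of regular functions on the part of $X_\infty$ over $X\setminus Z_1$. A regular function on a connected finite \'etale cover of a fibre over $B^\circ$ is constant, because the fibre is complete. Hence $\mathcal N$ acts trivially on $R$. The kernel of the action of $\SL_2(\QQ_\ell)$ on $R$ is thus a non-central normal subgroup, so it is the whole group. Consequently every regular function on $X\setminus Z_1$ is constant on Hecke orbits.

Consider the Hecke-stable curve $Z=Z_2\cap\dots\cap Z_d$. It meets $Z_1$ transversally, so $\theta$ is non-constant on a component of its inverse image. Therefore some coefficient $\varphi$ of the characteristic polynomial of $\theta$ over $X\setminus Z_1$ is non-constant on a component of $Z\setminus Z_1$. For a general point $x$ of this component, $\varphi$ takes the value $\varphi(x)$ only finitely often on $Z\setminus Z_1$. So the Hecke orbit of $x$ is finite.

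On the other hand, two points of $\SL_2(\QQ_\ell)/\SL_2(\ZZ_\ell)$ give the same point of this orbit only if they differ by a $K$-linear self-quasi-isogeny of the abelian variety at $x$. The semisimple algebra of its $K$-linear endomorphisms embeds in $\operatorname{End}^0(\GG_{1,x})=\QQ_p\times\QQ_p$, so it is commutative. Thus these quasi-isogenies lie in a torus of $\mathrm{GL}_2(\QQ_\ell)$. A torus has infinitely many orbits meeting the vertices of a given type in the Bruhat--Tits tree. So the Hecke orbit is infinite, a contradiction.
\end{proof}

The group $\Pi$ fixes a vertex of the tree of $\SL_2(k_\pP)$. Define $\Pi'$ by replacing this vertex with a neighbour, and put $\Pi^0=\Pi\cap\Pi'$.

\begin{lemma}\label{extend}
Let $G$ be a finite group of order prime to $p$. For each homomorphism $\rho:\Pi\to G$ there is a unique homomorphism $\rho':\Pi'\to G$ which agrees with $\rho$ on $\Pi^0$.
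\end{lemma}
\begin{proof}
A normal subgroup $J<\Pi'$ of index prime to $p$ surjects onto $\SL_2(\FF_p)$, so $J\Pi^0=\Pi'$. This gives uniqueness.

Let $\pi:\XX^0\to\XX$ be the finite morphism classifying subgroup schemes of order $p$ in $\GG_1$. Divide $\GG_1$ by the subgroup and change the dual factor dually. This defines a finite morphism $\pi':\XX^0\to\XX'$ to a component of the moduli scheme. Over $\CC$, the maps $\pi,\pi'$ are induced by the inclusions of $\Pi^0$ in $\Pi,\Pi'$.

At an ordinary geometric point $\GG_1$ has two subgroup schemes of order $p$, and at a supersingular point it has one. So, as for modular curves, the reduced special fibre of $\XX^0$ is a union $U\cup U'$. On $U$ the isogeny is Frobenius, and on $U'$ the complementary isogeny is Frobenius. Each of $\pi,\pi'$ maps each of $U,U'$ to the respective special fibre by a universal homeomorphism. Moreover $U\cap U'=\pi^{-1}(Z_1)$ as sets.

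As $p\nmid|G|$, the $G$-torsor defined by $\rho$ extends to a torsor $\mathcal Y$ on $\XX$ \cite[X.3.9]{SGA}. Finite \'etale covers are unchanged by universal homeomorphisms, and by passing from a proper $W$-scheme to its special fibre. Hence there is a torsor $\mathcal Y'$ on $\XX'$ with an isomorphism $\pi^*\mathcal Y\cong\pi'^*\mathcal Y'$ over $U$. By Lemma \ref{connected}, $U\cap U'$ is connected and $\pi_1(U\cap U')\to\pi_1(U')$ is surjective. So the restriction of the isomorphism to $U\cap U'$ extends over $U'$. The two isomorphisms glue and lift to $\XX^0$. The monodromy of $\mathcal Y'$ over $\CC$ is the required $\rho'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{csp}]
It suffices to show that the kernel of any homomorphism $\rho$ from $\Delta$ to a finite group $G$ contains a congruence subgroup. We use the following theorem of Prasad and Rapinchuk \cite[Theorem B]{PR}. Let $\mathcal P$ be a set of finite primes of $k$ at which $A$ splits. Suppose that it contains all but finitely many primes with a given Frobenius class in some finite Galois extension of $k$. Then every finite index subgroup of a $\mathcal P$-arithmetic subgroup of $\SL_1(A)$ contains a $\mathcal P$-congruence subgroup. (Their theorem assumes the Margulis--Platonov conjecture, which is known for quaternion algebras \cite[Section 9.2]{PlR}.)

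Let $K'$ be the Galois closure of $K$ over $\QQ$. Choose $\alpha\in k$ whose conjugates $\alpha=\alpha_1,\dots,\alpha_m$ are independent modulo squares in $K'$. For example, take valuation $1$ at one prime above a rational prime totally split in $K'$, and valuation $0$ at the other primes above it. Put $\Omega=K'(\sqrt{\alpha_1},\dots,\sqrt{\alpha_m})$, and let $\sigma\in\operatorname{Gal}(\Omega/K')$ change the sign of $\sqrt{\alpha_1}$ only. Its centralizer in $\operatorname{Gal}(\Omega/\QQ)$ is $\operatorname{Gal}(\Omega/k)$.

Let $\mathcal P$ be the set of primes of $k$ with Frobenius $\sigma$ which do not divide $n_0|G|d_\Omega$. By the description of the centralizer, these primes have degree one and pairwise different residue characteristics, all of which split completely in $K$.

For a finite set $\mathcal Q\subset\mathcal P$ let $\Delta^{\mathcal Q}$ be the $\mathcal Q$-arithmetic group of level $n_0$. It acts on the product of the trees at $\mathcal Q$, with a cube as strict fundamental domain. So it is the direct limit of the stabilizers of the faces of this cube. Suppose that $\rho$ has been extended to $\Delta^{\mathcal Q}$, and let $\pP\in\mathcal P\setminus\mathcal Q$. Lemma \ref{extend} applies to each face stabilizer $\Pi$. By uniqueness, the resulting maps $\rho'$ are compatible with inclusions of faces. The groups $\Pi,\Pi',\Pi^0$ are the face stabilizers of the next cube, so $\rho$ extends to $\Delta^{\mathcal Q\cup\{\pP\}}$. By induction $\rho$ extends to the $\mathcal P$-arithmetic group $\bigcup\Delta^{\mathcal Q}$, and the quoted theorem applies.
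\end{proof}

\subsection{Proof of Theorem A}
\begin{thm}\label{main}
None of the three cases of Theorem \ref{three} occurs.
\end{thm}
\begin{proof}
Put $q=q_\pP\in\{3,7\}$. By Lemma \ref{torsion}(1) there is an involution $z\in\Lambda^1$.

\emph{Step 1: the local quotient.} By (\ref{four}), $|\mathcal C|=2=h$. So $\Sigma_T$ has order $4$ and contains a class of odd valuation at $\pP$. It also contains a class $\varepsilon$ of even valuation which is not a square in $k_\pP$:
\begin{itemize}
\item For $d_k=453789$ take $\varepsilon=3$. It generates the square of an ideal and is a non-residue modulo $7$.
\item For $d_k=1397493$ take $\varepsilon=3$ again. The polynomial in Table \ref{fields} is Eisenstein at $3$ in the variable $x-1$, so $(3)=\pP^6$. Since $3\nmid N$, the element $-3$ is a square in $k_\pP$, while $-1$ is not.
\item For $d_k=1387029$, let $x$ be a root of the polynomial in Table \ref{fields}. Then $y=x^2-x$ satisfies $y^3-5y^2+4y+1=0$. So $\varepsilon=4-y$ is a totally positive unit, and $\varepsilon\equiv2\bmod\pP$.
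\end{itemize}
Let $\mathfrak P$ be the radical of $\OO_\pP$. By strong approximation, $\Lambda/\Lambda^1(\mathfrak P)$ is therefore isomorphic to $A_\pP^*/k_\pP^*(1+\mathfrak P)$, where $\Lambda^1(\mathfrak P)$ is the principal congruence subgroup. This group is dihedral of order $2(q+1)$. The image of $\Lambda^1$ is its commutator subgroup, which is cyclic of order $(q+1)/2$. The image of $z$ is the central involution.

By Proposition \ref{csp}, every homomorphism from $\OO^1$ to a finite group extends continuously to $\prod_v\OO^1_v$. The field $k$ has no prime of norm $2$, so for $v\ne\pP$ the abelianization of $\OO^1_v=\SL_2(\OO_{k,v})$ has odd order. Also $1+\mathfrak P$ is a pro-$q$ group. Hence a character of $\Lambda$ of $2$-power order factors through the dihedral group. It follows that
\begin{equation}\label{character}
\text{every character of $\Lambda$ of $2$-power order is trivial on $\Lambda^1$.}
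\end{equation}

\emph{Step 2: the case $q=3$.} By Lemma \ref{fibre}, $\Gamma_1=\Lambda$ and $\chi(\Phi)=2$. The virtual representation $\sum_j(-1)^jH^j(F,\OO_F)$ of $\Lambda$ has dimension $\pm2$. The involution $z$ acts freely on $F$, so its trace is $0$. Hence the determinant of this virtual representation takes the value $-1$ at $z$. A suitable odd power of the determinant contradicts (\ref{character}).

\emph{Step 3: the case $q=7$.} By Lemma \ref{fibre}, either $\Gamma_1=\Lambda$ and $\chi(\Phi)=4$, or $[\Lambda:\Gamma_1]=2$ and $\chi(\Phi)=2$. In both cases $\Gamma_1\supset\Lambda^1$, by (\ref{character}).

For $v\ne\pP$ let $P$ be the image of $\OO^1_v$ in $\operatorname{Aut}(F)$. We show that $P=1$. Since $q_v\ge27$, the group $P$ is perfect, and each non-trivial quotient of it has order at least $|\PSl_2(\FF_{27})|=9828$. Write $P=\Psi/\Phi$ with $\Psi<G_2\times\dots\times G_r$, and let $\Phi_j\subset\Psi_j$ be the projections to $G_j$.

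The kernel of $\Phi\to\Phi_j$ is a torsion-free lattice in the remaining factors, so $\chi(\Phi_j)\le\chi(\Phi)\le4$. Every irreducible lattice has $\chi\ge1/84$, by Hurwitz's bound in dimension one and by \cite[Theorem 1.1]{Dz2} in higher dimension. Thus the quotient $\Psi_j/\Phi_j$ of $P$ has order at most $336$, and so it is trivial.

Let $P_j$ be the image of $\Psi\cap(G_2\times\dots\times G_j)$ in $P$. Since $\Psi_j=\Phi_j$, every element of $P$ has a representative with trivial $j$-th component. Hence $[P,P_j]\subset P_{j-1}$, where $P_1=1$ and $P_r=P$. So $P$ is nilpotent as well as perfect, and $P=1$.

Consequently $\Gamma_1$ acts on $F$ through $\Gamma_1/\Lambda^1(\mathfrak P^e)$ for some $e\geq1$. This is an extension of the image of $\Gamma_1$ in the dihedral group by a $7$-group. A Sylow $2$-subgroup containing $z$ is isomorphic to that image. In both cases it contains a cyclic group of order $2\chi(\Phi)$ whose involution is $z$. Since $z$ has no fixed point, this cyclic group acts freely on $F$. Its order must then divide $\chi(\Phi)$, which is absurd.
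\end{proof}

Thus (\ref{assumption}) never holds, that is, $d\le4$ and $m\le5$. Every factor has $\chi\le1$ by Lemma \ref{fibre}. For each $d$ there are only finitely many conjugacy classes of arithmetic lattices of bounded covolume \cite{Bo}. This completes the proof of Theorem A.

\section{Examples}\label{examples}
Let $\Lambda$ be an irreducible cocompact lattice of odd dimension $d$. By Matsushima and Shimura \cite{MS}, applied to a torsion-free normal subgroup, the even cohomology of $X_\Lambda$ is spanned by products of the area forms. The odd cohomology lies in degree $d$. It is the sum of $2^d$ pieces, according to the coordinates in which a harmonic form is holomorphic.

\begin{lemma}\label{pair}
For $i=1,2$ let $\Lambda_i$ be an irreducible cocompact lattice of odd dimension $n_i$ with $b_{n_i}(X_{\Lambda_i})=0$. Let $\rho_i:\Lambda_i\to G$ be surjections onto a finite group, with torsion-free kernels. Suppose that $|G|\chi(\Lambda_1)\chi(\Lambda_2)=1$ and that no non-trivial element of $G$ is the image of torsion elements of both $\Lambda_1$ and $\Lambda_2$. Then $\Gamma=\{(\gamma_1,\gamma_2):\rho_1(\gamma_1)=\rho_2(\gamma_2)\}$ defines a fake $(\PP^1)^{n_1+n_2}$ of type $(n_1,n_2)$.
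\end{lemma}
\begin{proof}
The group $\Gamma$ is torsion-free and $\chi(\Gamma)=1$. We have $X_\Gamma=(X_{\ker\rho_1}\times X_{\ker\rho_2})/G$. On each of the two factors, $G$ acts trivially on the even cohomology and has no invariants in the odd cohomology. By the K\"unneth formula the odd Betti numbers of $X_\Gamma$ vanish. So its Betti numbers add up to its Euler number $2^{n_1+n_2}$, and the products of area forms span its cohomology.
\end{proof}

To verify $b_3=0$ we use the following observation. Let $\OO$ be a maximal order, $d=3$, and let $\Lambda<\OO^1/\{\pm1\}$ be a lattice normalized by $\OO^*$. Suppose that $k$ has units of all signs. Then $\OO^*$ permutes the eight pieces of $H^3(X_\Lambda)$ transitively, by Eichler's norm theorem. The elliptic points $x$ are isolated, of orders $j_x$, and so
\begin{equation}\label{euler}
8-b_3(X_\Lambda)=-8\chi(\Lambda)+\sum_x\Big(1-\frac1{j_x}\Big)\ \in\ 8\ZZ.
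\end{equation}
In particular, $b_3=0$ as soon as the middle expression is positive.

\begin{thm}\label{ex31}
There is a fake $(\PP^1)^4$ of type $(3,1)$ whose first factor is defined over the quintic field of discriminant $24217$.
\end{thm}
\begin{proof}
Let $k=\QQ(x)$, where $x^5-5x^3-x^2+3x+1=0$. Then $\zeta_k(-1)=-4/3$ \cite[Section 5]{Dz}. The elements $x-2$ and $2x+1$ generate the same prime of norm $5$. The five conjugates of $x$ are separated by $-1,-\frac12,0,1$. So the units $-1$, $x+1$, $x$, $x-1$ and $(2x+1)/(x-2)$ have independent signs.

Let $A$ be ramified at two real places and nowhere else, and put $\Lambda_1=\OO^1/\{\pm1\}$ for a maximal order $\OO$. Then $\chi(\Lambda_1)=1/12$. The only abelian subfield of $k$ is $\QQ$, so non-trivial torsion elements have order $2$ or $3$. Both orders occur, by Lemma \ref{torsion}. Since $-\frac23+\frac12+\frac23>0$, equation (\ref{euler}) gives $b_3=0$. Reduction modulo $x-2$ is a surjection onto $G=\PSl_2(\FF_5)$ with torsion-free kernel.

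Let $\Lambda_2$ be the triangle group of signature $(5,5,5)$, so that $\chi(\Lambda_2)=1/5$ and $b_1=0$. The matrices $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ generate $G$. They and their product have order $5$ in $G$, which gives a surjection $\Lambda_2\to G$ with torsion-free kernel. As $|G|=60$, Lemma \ref{pair} applies.
\end{proof}

\begin{thm}\label{ex33}
There is a fake $(\PP^1)^6$ of type $(3,3)$.
\end{thm}
\begin{proof}
Let $k=\QQ(x)$, where $x^3-x^2-3x+1=0$. This is the non-Galois cubic field of discriminant $148$, and $\zeta_k(-1)=-1/3$ (see \cite{Dz2}). The units $-1,x,x-2$ have independent signs. The primes $(x-1)$ and $(x+2)$ have norms $2$ and $5$. Let $A$ be ramified exactly at these two primes, and put $\Lambda=\OO^1/\{\pm1\}$ for a maximal order $\OO$. Then $\chi(\Lambda)=1/3$. The second prime splits in $k(\sqrt{-1})$, and both are inert in $k(\sqrt{-3})$. So $\Lambda$ has elliptic points, and all of them have order $3$.

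Reduction at the two primes maps $\OO^1$ onto $\mu_3\times\mu_6\subset\FF_4^*\times\FF_{25}^*$. This gives a surjection $\rho:\Lambda\to\FF_3^2$. An element of order $3$ has non-zero image in both coordinates. So $\ker\rho$ is torsion-free, and torsion maps into the two lines $\ell_\pm=\{(u,\pm u)\}$.

An element of $\OO$ whose reduced norm is a totally positive generator of $(x+2)$ normalizes $\Lambda$ and exchanges $\ell_+$ and $\ell_-$. Hence each line accounts for the same number $\nu>0$ of elliptic points. The group $\rho^{-1}(\ell_+)$ is normalized by $\OO^*$, has $\chi=1$, and has $3\nu$ elliptic points. So (\ref{euler}) gives $4\mid\nu$. For $\Lambda$, the middle expression in (\ref{euler}) is then $-\frac83+\frac43\nu>0$, and $b_3(X_\Lambda)=0$.

Now apply Lemma \ref{pair} with $\Lambda_1=\Lambda_2=\Lambda$ and $\rho_1=\rho$. For $\rho_2$ take $\rho$ followed by $(u,v)\mapsto(u+v,u-v)$, which sends $\ell_\pm$ to the coordinate axes.
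\end{proof}

\begin{thm}\label{types}
A fake $(\PP^1)^n$ of type $(n_1,\dots,n_r)$ exists if and only if $\sum n_i$ is even and all $n_i\le4$.
\end{thm}
\begin{proof}
Necessity follows from Theorem A and the sign of the Euler number. The types $(1,1)$, $(2)$ and $(4)$ occur by \cite{BCG}, \cite{Sh} and \cite{Dz}. The types $(3,1)$ and $(3,3)$ occur by Theorems \ref{ex31} and \ref{ex33}. If $\sum n_i$ is even, the odd entries can be paired off, and we take a product of these examples.
\end{proof}

Our last example extends Beauville's surface, a quotient of the product of two Fermat quintics. The group does not act faithfully on the individual curves when $n>2$, in accordance with \cite{DT}.

\begin{thm}\label{cyclic}
For every even $n$ there is a fake $(\PP^1)^n$ of type $(1,\dots,1)$ which is not a product.
\end{thm}
\begin{proof}
Let $\Lambda$ be the triangle group $(5,5,5)$ and $(x,y):\Lambda\to\FF_5^2$ its abelianization. The kernel uniformizes the Fermat quintic. Choose coordinates so that torsion maps into the three lines $x=0$ and $x=\pm y$. A character $\alpha x+\beta y$ occurs in $H^1$ of the quintic only if it is non-trivial on all three lines, that is, only if $\beta\ne0$ and $\alpha\in\{0,\pm2\beta\}$.

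Put $c_1=2$ and $c_i=1$ for the other $i\in\ZZ/n$. Define $\Gamma<\Lambda^n$ by the equations $x_i=c_iy_{i+1}$. It has index $5^n$, so $\chi(\Gamma)=1$. A torsion element satisfies $c_iy_{i+1}\in\{0,\pm y_i\}$ for all $i$. This gives $2y_1\in\{0,\pm y_1\}$, so all $x_i,y_i$ vanish. Hence $\Gamma$ is torsion-free.

By the K\"unneth formula, any cohomology beyond the products of area forms requires a non-zero character $\sum t_i(x_i-c_iy_{i+1})$ each of whose components is trivial or occurs in $H^1$. Then $t_i\in\{0,\pm2c_{i-1}t_{i-1}\}$ for all $i$, so $t_1\in\{0,\pm2^{n+1}t_1\}$. Since $n$ is even, all $t_i$ vanish. Thus $X_\Gamma$ is a fake $(\PP^1)^n$.

A product decomposition of $X_\Gamma$ would split $\Gamma$ along a partition of the coordinates, separating some $i$ from $i+1$. Then $x_i$ would vanish on $\Gamma$, which is false.
\end{proof}

\section{Tables}\label{tables}
The bounds for $a$ and $b$ in Table \ref{constants} follow by expanding the two kernels in powers of $e^{-x}$ and using Poitou's formula \cite{Po}
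\begin{multline*}
2\int_0^\infty(1-f(x\sqrt y))e^{-x}dx=2+\frac{33}{10y}-\frac3{20y^2}+\Big(\frac3{80y^3}+\frac3{4y^2}\Big)\log(1+4y)\\
-\Big(\frac3y+\frac{12}5\Big)\frac{\arctan2\sqrt y}{\sqrt y}.
\end{multline*}
For $\kappa$ only the prime powers $q\le19$ need to be checked, since $\log\frac{q^2}{2q+2}>2.39$ for $q\ge23$. In both cases the minimum is at $q=2$, where the values are $1.64\ldots$ and $2.34\ldots$.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
$\tau$&$a>$&$b>$&$E<$&$\kappa>$\\ \hline
$1$&$2.631$&$0.671$&$7.54$&$1.6$\\
$2/3$&$2.835$&$0$&$11.31$&not used\\
$1/2$&$2.930$&$0.865$&$15.08$&$2.3$\\ \hline
\end{tabular}
\caption{Constants in the discriminant bound}\label{constants}
\end{table}

The lists of totally real fields are those of \cite{Vo}. The quintic fields with $d_k<101833$ have discriminants
$$14641,\ 24217,\ 36497,\ 38569,\ 65657,\ 70601,\ 81509,\ 81589,\ 89417.$$
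There are $27$ sextic fields with $d_k<1.531\cdot10^6$, and their values $\zeta_k(-1)$ are tabulated in \cite[Section 5]{Dz}. Table \ref{fields} contains the first six quintic fields and the five of these sextic fields for which $128/\zeta_k(-1)$ is an integer. Every polynomial in it is irreducible modulo $2$, so $2$ is inert in every field listed. The last column follows from the fact that a prime of norm $q$ gives a root of the polynomial in $\FF_q$.

\begin{table}[ht]
\centering
\begin{tabular}{|r|l|c|c|}
\hline
$d_k$&defining polynomial&$\zeta_k(-1)$&no prime of norm\\ \hline
$14641$&$x^5-x^4-4x^3+3x^2+3x-1$&&$3,5,7,9$\\
$24217$&$x^5-5x^3-x^2+3x+1$&$-4/3$&$3,7$\\
$36497$&$x^5-2x^4-3x^3+5x^2+x-1$&&\\
$38569$&$x^5-5x^3+4x-1$&&\\
$65657$&$x^5-x^4-5x^3+2x^2+5x+1$&&\\
$70601$&$x^5-x^4-5x^3+2x^2+3x-1$&&\\ \hline
$453789$&$x^6-x^5-6x^4+6x^3+8x^2-8x+1$&$16/3$&$<27$, except $7$\\
$592661$&$x^6-x^5-5x^4+4x^3+5x^2-2x-1$&$8$&$3,5,9$\\
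$1134389$&$x^6-2x^5-4x^4+6x^3+4x^2-3x-1$&$64/3$&$3,5$\\
$1387029$&$x^6-3x^5-2x^4+9x^3-x^2-4x+1$&$32$&\\
$1397493$&$x^6-3x^5-3x^4+10x^3+3x^2-6x+1$&$32$&\\ \hline
\end{tabular}
\caption{Quintic and sextic fields. Entries which are not needed are left blank.}\label{fields}
\end{table}

\clearpage
\end{document}
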